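\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\ct}{ct}
\newcommand{\R}{\mathbb R}
\newcommand{\Hyp}{\mathbb H}

\begin{document}

\title[The Payne--P\'olya--Weinberger inequality in nonpositive curvature]
{A proof of the sharp Payne--P\'olya--Weinberger inequality on
Cartan--Hadamard manifolds and their minimal submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp Payne--P\'olya--Weinberger inequality for domains in
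Cartan--Hadamard manifolds and in their minimal submanifolds, in every
dimension and codimension. More precisely, among all such $n$-dimensional
Lipschitz domains with a given first Dirichlet eigenvalue, the Euclidean
ball is the only minimizer of the sum of the reciprocals of the first $n$
spectral gaps. Under a negative upper curvature bound we also obtain the
sharp comparison of the first gap with that of a hyperbolic ball.
\end{abstract}

\maketitle

\section{Introduction}

In this paper $N$ is an $m$-dimensional Cartan--Hadamard manifold, that is,
a complete simply connected Riemannian manifold with sectional curvature
$\sec\le0$, and $\iota:\Sigma^n\to N$ is a smooth isometric minimal
immersion with $2\le n\le m$. The case $\Sigma=N$ is included. A domain is a
connected, relatively compact open set $\Omega\subset\Sigma$ with Lipschitz
boundary. We denote by
\[
 0<\lambda_1(\Omega)<\lambda_2(\Omega)\le\lambda_3(\Omega)\le\cdots
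\]
the eigenvalues, repeated according to multiplicity, of
\[
\begin{cases}
 -\Delta u=\lambda u&\text{in }\Omega,\\
 u=0&\text{on }\partial\Omega,
\end{cases}
\]
where $\Delta$ is the Laplace--Beltrami operator of $\Sigma$. The $k$th
positive zero of the Bessel function $J_\nu$ is written $j_{\nu,k}$.

Payne, P\'olya and Weinberger \cite{PPW56} showed that
$\lambda_2/\lambda_1\le3$ for plane domains, by an argument that gives
$1+4/n$ in $\R^n$, and they conjectured that the ball has the largest ratio.
Ashbaugh and Benguria \cite{AB92} confirmed this: for $\Omega\subset\R^n$,
\begin{equation}\label{eq:PPW}
 \frac{\lambda_2(\Omega)}{\lambda_1(\Omega)}
 \le\Lambda_n:=\frac{j_{n/2,1}^2}{j_{n/2-1,1}^2}.
\end{equation}
Comparisons with geodesic balls were later found in the hemisphere
\cite{AB01} and in hyperbolic space \cite{BL07}. These proofs rearrange the
first eigenfunction and the trial functions together. They rely on the
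geodesic balls of the space being isoperimetric, a property that is lost in
variable curvature. This leaves the following problem.

\begin{problem}\label{prob}
Does \eqref{eq:PPW} hold, with the Euclidean constant, for domains in every
Cartan--Hadamard manifold? Does it hold for domains in minimal submanifolds?
\end{problem}

The closest work on the first question is that of Edelen \cite{Ede17}. He
bounds $\lambda_2-\lambda_1$ by the gap of a ball in a space form. His
estimate involves an isoperimetric constant and a factor depending on the
diameter and on a lower Ricci bound, and it is sharp for balls in space
forms. On the second question, the original argument of \cite{PPW56} was
carried over to minimal submanifolds of Euclidean space
\cite{Che75,CC08,EHI09}. It gives the constant $1+4/n$; for surfaces this is
$3$, whereas $\Lambda_2\approx2.539$. To our knowledge both questions have
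remained open, the second even for minimal surfaces in $\R^3$.

The second eigenvalue of a ball has multiplicity $n$, and Ashbaugh and
Benguria \cite{AB93} proposed a stronger form of \eqref{eq:PPW} involving
the reciprocals of the first $n$ gaps. The Neumann counterpart of that
conjecture was recently proved by He, Li and Tang \cite{HLT26} with a matrix
method, which has since been extended to Neumann problems in space forms
\cite{YZ26} and rank-one symmetric spaces \cite{Men26}. Li, Tang and Zhang
\cite{LTZ26} proved the Dirichlet conjecture for domains in $\R^n$.

We answer both parts of Problem~\ref{prob} affirmatively, in this stronger
form.

\begin{theorem}\label{thm:main}
Let $\Omega$ be a domain in an $n$-dimensional minimally immersed
submanifold of a Cartan--Hadamard manifold, of any codimension $m-n\ge0$.
Then
\begin{equation}\label{eq:main}
 \sum_{i=1}^n\frac{\lambda_1(\Omega)}{\lambda_{i+1}(\Omega)-\lambda_1(\Omega)}
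 \ge\frac{n}{\Lambda_n-1}.
\end{equation}
In particular, $\lambda_2(\Omega)/\lambda_1(\Omega)\le\Lambda_n$. In either
inequality, equality holds exactly when $\Omega$ is isometric to a Euclidean
ball.
\end{theorem}

The ratio bound follows from \eqref{eq:main} because the first term of the
sum is the largest. For $\Sigma=N=\R^n$, inequality \eqref{eq:main} is the
theorem of \cite{LTZ26}, which we do not use. When the curvature is bounded
away from zero, the first gap can be compared with the hyperbolic model.

\begin{theorem}\label{thm:hyp}
Suppose in addition that $\sec\le-1$ on $N$. Let $B$ be a geodesic ball in
the hyperbolic space $\Hyp^n$ with $\lambda_1(\Omega)\le\lambda_1(B)$. Then
\[
 \lambda_2(\Omega)-\lambda_1(\Omega)\le\lambda_2(B)-\lambda_1(B),
\]
with equality exactly when $\Omega$ is isometric to $B$.
\end{theorem}

For $\Sigma=N=\Hyp^n$ and $\lambda_1(\Omega)=\lambda_1(B)$, this is the
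theorem of Benguria and Linde \cite{BL07}. For Cartan--Hadamard manifolds,
the two theorems remove the Ricci bound, the diameter and the isoperimetric
constant from Edelen's estimate.

\subsection{Proof strategy}
We take the trial functions $P_i=g(r)\theta_i$ of \cite{AB92}, written in
polar coordinates of $N$ about a center of mass as in \cite{Wei56}. Their
mass and stiffness matrices are formed with the weight $u^2$, where $u$ is
the first eigenfunction.

The guiding idea comes from \cite{HLT26}. The trial functions are estimated
together. The angular imbalance among them is a trace-free defect, so its
first-order effect cancels, and convexity of the reciprocal gives the
second-order effect a favorable sign. We use this idea in dual form. If
\eqref{eq:main} fails, the gaps determine weights $w_i$ with
$\sum_{i\le n}(w_i-1)\le0$, and convexity leaves a gain $cS^2$, where the
matrix $S$ measures the deviation of the gaps from those of the ball.

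In \cite{HLT26} the comparison with the ball is made by mass
transplantation, which is not available here. We replace it by the identity
\[
 \int_\Omega\Bigl(\lambda_1f+\dv\bigl(\tfrac12\nabla f+fV\bigr)
 +f|V|^2\Bigr)u^2=\int_\Omega f\,|\nabla u-uV|^2 ,
\]
a weighted form of the classical vector field method for first eigenvalues;
see \cite{BM07} for that method on submanifolds. We choose $f=1-g^2$, and
$V$ is the logarithmic gradient of the ground state of the ball plus a
correction proportional to $\theta^\top S\theta$. The correction cancels the
term linear in $S$, and the gain $cS^2$ pays for its square. The field
$\frac12\nabla f+fV$ is a negative multiple of $\nabla r$ inside the
comparison ball. For this reason only an upper curvature bound is needed.

\subsection{Organization of the paper}
The algebraic part of the argument is in Section~\ref{sec:matrix}, and the
estimates for the radial functions are in Section~\ref{sec:radial}.
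Theorems~\ref{thm:main} and~\ref{thm:hyp} are proved in
Sections~\ref{sec:proof} and~\ref{sec:hyp}. Section~\ref{sec:future} lists
some questions that we leave open.

\section{Matrix tools for reciprocal gap sums}\label{sec:matrix}

Let $u=u_1>0,u_2,u_3,\dots$ be orthonormal Dirichlet eigenfunctions of
$\Omega$, and put
\[
 \gamma_i=\lambda_{i+1}(\Omega)-\lambda_1(\Omega),\qquad
 \Gamma=\diag(\gamma_1,\dots,\gamma_m).
\]
The symbol $\succeq$ denotes the usual order on symmetric matrices. We begin
with a weighted trace form of the Ritz principle. The choice of basis in it
is standard; compare \cite{AB93,CC08}.

\begin{lemma}\label{lem:Ritz}
Let $P:\overline\Omega\to\R^m$ be Lipschitz with $\int_\Omega Pu^2=0$. There
is an orthonormal basis of $\R^m$ in which the matrices
\[
 M_{ij}=\int_\Omega P_iP_j\,u^2,\qquad
 K_{ij}=\int_\Omega\langle\nabla P_i,\nabla P_j\rangle\,u^2
\]
satisfy $K_{ii}\ge\gamma_iM_{ii}$ for all $i$. Hence, for
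$W=\diag(w_1,\dots,w_m)\succeq0$,
\[
 \tr\bigl(W(\Gamma M-K)\bigr)
 =\int_\Omega\sum_{i=1}^mw_i\bigl(\gamma_iP_i^2-|\nabla P_i|^2\bigr)u^2\le0 .
\]
\end{lemma}

\begin{proof}
By Gram--Schmidt, choose the basis so that $\int_\Omega Pu\,u_{k+1}$ lies in
the span of the first $k$ basis vectors, for $1\le k<m$. Then
$P_iu\in H^1_0(\Omega)$ is orthogonal to $u_1,\dots,u_i$. Therefore
\[
 \lambda_{i+1}M_{ii}\le\int_\Omega|\nabla(P_iu)|^2=\lambda_1M_{ii}+K_{ii},
\]
where the equality comes from testing $-\Delta u=\lambda_1u$ with $P_i^2u$.
\end{proof}

The next proposition supplies the weights. It plays the role of the matrix
convexity inequality in \cite[Section~2]{HLT26}, and it retains the
quadratic gain.

\begin{proposition}\label{prop:weights}
Let $\gamma>0$ and $\tau\ge c>0$, and suppose that
$\sum_{i=1}^n1/\gamma_i\le n/\gamma$. Then there are matrices
$W=\diag(w_1,\dots,w_m)$ and $S=\diag(s_1,\dots,s_m)$ such that
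\begin{equation}\label{eq:weights}
\begin{gathered}
 w_1\ge\dots\ge w_n=\dots=w_m>0,\qquad \sum_{i=1}^nw_i\le n,\\
 w_i\gamma_i\ge\gamma-\tau,\qquad |s_i|<1\qquad(1\le i\le m),
\end{gathered}
\end{equation}
and, for every number $h\ge c$,
\begin{equation}\label{eq:gain}
 W(\Gamma+hI)\succeq(\gamma+h)I+(h-\tau)S+cS^2 .
\end{equation}
\end{proposition}

\begin{proof}
For $i\le n$ put
\[
 e_i=\frac{\gamma-\gamma_i}{\gamma+\tau},\qquad
 d_i=\frac{\gamma}{\gamma_i}\,e_i,\qquad
 w_i=1+d_i=\frac{\tau+\gamma^2/\gamma_i}{\gamma+\tau}.
\]
These weights are positive and nonincreasing, and their sum is at most $n$
by hypothesis. Also $w_i\gamma_i=\gamma-\tau e_i\ge\gamma-\tau$.

Let $s_i=e_i\in[0,1)$ if $\gamma_i\le\gamma$, and $s_i=d_i\in(-1,0)$
otherwise. The numbers $d_i,e_i$ have the same sign, and $s_i$ is the one of
smaller modulus. Thus
\[
 d_i-e_i=\frac{\gamma+\tau}{\gamma}\,d_ie_i\ge s_i^2 .
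\]
Moreover,
\[
 w_i(\gamma_i+h)-(\gamma+h)=hd_i-\tau e_i=
 \begin{cases}
 (h-\tau)s_i+h(d_i-e_i),&\gamma_i\le\gamma,\\
 (h-\tau)s_i+\tau(d_i-e_i),&\gamma_i>\gamma.
 \end{cases}
\]
Since $h,\tau\ge c$, this gives the $i$th diagonal entry of
\eqref{eq:gain}. For $i>n$ take $w_i=w_n$ and $s_i=s_n$, and use
$\gamma_i\ge\gamma_n$.
\end{proof}

\section{The radial trial functions}\label{sec:radial}

Put $\nu=n/2-1$, $\lambda=j_{\nu,1}^2$ and $\gamma=j_{\nu+1,1}^2-\lambda$.
The unit ball of $\R^n$ has first eigenvalue $\lambda$, and its next $n$
eigenvalues equal $\lambda+\gamma$. We write $t=r^2$. A prime denotes
$d/dr$ and a dot denotes $d/dt$. Set
\[
 \alpha_k=\frac{j_{\nu,k}^2}{j_{\nu,1}^2},\quad
 \beta_k=\frac{j_{\nu+1,k}^2}{j_{\nu+1,1}^2},\qquad
 z=\prod_{k\ge1}\Bigl(1-\frac t{\alpha_k}\Bigr),\quad
 \tilde z=\prod_{k\ge1}\Bigl(1-\frac t{\beta_k}\Bigr).
\]
By the product formula for $J_\nu$ \cite[\S15.41]{Wat44}, $z$ and $\tilde z$
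are the ground states of the unit balls in $\R^n$ and $\R^{n+2}$. The radial
factor of \cite{AB92} is
\[
 g=Cr\tilde z/z\quad\text{on }[0,1],\qquad g=1\quad\text{on }[1,\infty).
\]
The factors with $k=1$ cancel, so $g/r$ is a positive analytic function of
$t\in[0,1]$. We choose $C$ so that $g(1)=1$. With $b=z'/z$, we have on
$(0,1)$
\begin{equation}\label{eq:ODE}
\begin{gathered}
 b'+\frac{n-1}{r}b+b^2+\lambda=0,\\
 g''+\Bigl(\frac{n-1}{r}+2b\Bigr)g'+\Bigl(\gamma-\frac{n-1}{r^2}\Bigr)g=0.
\end{gathered}
\end{equation}
Define
\begin{equation}\label{eq:A}
 A=-\frac br=\sum_{k\ge1}\frac2{\alpha_k-t},\qquad
 \tilde A=\sum_{k\ge1}\frac2{\beta_k-t},\qquad p=\tilde A-A .
\end{equation}
Then $rg'/g=1-tp$, and $p$ is analytic in a disc $|t|<1+\varepsilon$. The use
of these expansions and of the ordering of the zeros follows \cite{AB92}.

\begin{lemma}\label{lem:p}
The function $p$ is nondecreasing and convex for $t\in[0,1]$, with
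$p(0)\ge1/3$ and $p(1)=1$. Furthermore, $A(0)=\lambda/n$ and $\gamma\ge n+5$.
\end{lemma}

\begin{proof}
Watson's formula \cite[\S15.6]{Wat44} reads
\[
 \frac{d}{d\nu}\log j_{\nu,k}
 =2\int_0^\infty K_0(2j_{\nu,k}\sinh v)\,e^{-2\nu v}\,dv .
\]
The Macdonald function $K_0$ is decreasing, so $j_{\nu,k}/j_{\nu,1}$ is
nonincreasing in $\nu$. Hence $\beta_k\le\alpha_k$, and all Taylor
coefficients of $p$ are nonnegative. This proves monotonicity and convexity.

The first equation in \eqref{eq:ODE}, in dimensions $n$ and $n+2$, becomes
\begin{equation}\label{eq:Riccati}
 2t\dot A=\lambda-nA+tA^2,\qquad
 2t\dot{\tilde A}=\lambda+\gamma-(n+2)\tilde A+t\tilde A^2 .
\end{equation}
Subtraction gives
\[
 2t\dot p=\gamma-(n+2)p+tp^2-2A(1-tp).
\]
As $t\uparrow1$ we have $(1-t)A\to2$. Hence $p(1)=1$ and
$A(1-tp)\to2+2\dot p(1)$. Passing to the limit yields
$\gamma=n+5+6\dot p(1)\ge n+5$.

Next, choose $t\in(0,1)$ with $tA(t)=n/2$. Since $\dot A\ge2/(1-t)$,
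\eqref{eq:Riccati} gives
\[
 \lambda=2t\dot A+\frac{n^2}{4t}
 \ge\frac{4t}{1-t}+\frac{n^2}4\cdot\frac{1-t}{t}+\frac{n^2}4
 \ge\frac{n(n+8)}4 ,
\]
a bound due to Lorch \cite{Lor93}. Comparing coefficients in
\eqref{eq:Riccati}, we find that $A(0)=\lambda/n$ and that the coefficient
of $t^2$ in $A$ is $2A(0)^3/((n+2)(n+4))$. The same formula holds for
$\tilde A$, with $n+2$ in place of $n$. As the coefficient of $t^2$ in $p$
is nonnegative, $(\tilde A(0)/A(0))^3\ge(n+6)/(n+2)$. Therefore
\[
 p(0)\ge\frac{A(0)}3\log\frac{n+6}{n+2}
 \ge\frac{n+8}{12}\cdot\frac4{n+6}>\frac13 .\qedhere
\]
\end{proof}

It follows that $g'(1)=0$, so that $g$ is $C^1$ on $[0,\infty)$, and that
\begin{equation}\label{eq:gprime}
 rg'/g\ge1-t\qquad(0<r\le1).
\end{equation}
The two functions that enter the proof are
\[
 f=1-g^2,\qquad h=\frac1{r^2}-\frac{g'^2}{g^2}.
\]
Thus $h=p(2-tp)$ for $r\le1$, while $f=0$ and $h=1/r^2$ for $r\ge1$.

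\begin{lemma}\label{lem:hf}
On $(0,1)$ we have
\[
 \frac59\le h\le2,\qquad \sup h-\inf h\le1,\qquad
 \frac f{g^2}\ge(1-t)^2\max\Bigl\{\frac12,\frac1{3t}\Bigr\}.
\]
\end{lemma}

\begin{proof}
On $[0,1]^2$, the function $H(p,t)=p(2-tp)$ is nondecreasing in $p$, and
$-1\le\partial_tH\le0$. The first assertion follows from $1/3\le p\le1$.

Let $t_1<t_2$, and write $p_i=p(t_i)$ and $p_0=p(0)$. On the one hand,
\[
 H(p_1,t_1)-H(p_2,t_2)\le H(p_2,t_1)-H(p_2,t_2)\le1 .
\]
On the other hand, convexity gives
$\delta:=p_2-p_0\le(1-p_0)t_2\le2p_0t_2$, so
\begin{align*}
 H(p_2,t_2)-H(p_1,t_1)&\le H(p_2,t_2)-H(p_0,t_2)\\
 &=\delta\bigl(2-t_2(\delta+2p_0)\bigr)\le\delta(2-\delta)\le1 .
\end{align*}

Finally, integrating \eqref{eq:gprime} from $r$ to $1$ gives
$g^{-2}\ge e^{-(1-t)}/t$. Since $e^{-v}\ge1-v+v^2/2-v^3/6$, we obtain
$f/g^2\ge(1-t)^2(2+t)/(6t)$, which implies the last assertion.
\end{proof}

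We now construct the radial profile of the correction. On $(0,1)$ put
$\rho=z^2r^{n-1}$ and
\[
 \tau=\frac{\int_0^1hg^2\rho\,dr}{\int_0^1g^2\rho\,dr}\in\Bigl[\frac59,2\Bigr],
 \qquad
 Y(r)=\frac1{\rho(r)}\int_0^r(h-\tau)g^2\rho .
\]
Then $|h-\tau|\le1$, and
\begin{equation}\label{eq:Y}
 Y'+\Bigl(\frac{n-1}r+2b\Bigr)Y=(h-\tau)g^2 .
\end{equation}

\begin{lemma}\label{lem:Y}
On $(0,1)$ the derivative $Y'$ is bounded, and
\begin{equation}\label{eq:Ybound}
 |Y|\le\tfrac12\,g^2r(1-t).
\end{equation}
Consequently,
\begin{equation}\label{eq:Ycons}
 |Y|<gg',\qquad \frac{Y^2}f\le\frac{g^2}2,\qquad
 \frac{n|Y|}r\le f\,(nA-\lambda).
\end{equation}
\end{lemma}

\begin{proof}
In the variable $t$, the measure $g^2\rho\,dr$ is a multiple of
$t^{n/2}\tilde z^2\,dt$. Let $\varpi$ be the corresponding probability
density on $(0,1)$ and $F$ its distribution function. By the product
formula, $\varpi$ is log-concave. We claim that
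\begin{equation}\label{eq:crossratio}
 F(t)\bigl(1-F(t)\bigr)\le t(1-t)\,\varpi(t).
\end{equation}
This is the one-dimensional cross-ratio isoperimetric inequality (see
\cite{LV07}), and its proof is short. Let $L=\dot\varpi(t)/\varpi(t)$.
Integrating $\varpi(t+v)\le\varpi(t)e^{Lv}$ on each side of $t$ gives
\begin{align*}
 \frac{\varpi}{F}+\frac{\varpi}{1-F}
 &\ge\frac L{1-e^{-Lt}}+\frac L{e^{L(1-t)}-1}\\
 &=\frac L2\coth\frac{Lt}2+\frac L2\coth\frac{L(1-t)}2
 \ge\frac1t+\frac1{1-t},
\end{align*}
with the limiting interpretation if $L=0$. This is \eqref{eq:crossratio}.

The integral of $(h-\tau)\varpi$ over $(0,t)$ equals $F(1-F)$ times the
difference of the $\varpi$-averages of $h$ over $(0,t)$ and $(t,1)$. By
Lemma~\ref{lem:hf}, its modulus is at most $F(1-F)$. Since
\[
 Y=\frac{g^2}{2r\varpi(t)}\int_0^t(h-\tau)\varpi ,
\]
we obtain \eqref{eq:Ybound}. Then \eqref{eq:Y} shows that $Y'$ is bounded,
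because $(1-t)b$ is bounded.

The first inequality in \eqref{eq:Ycons} now follows from
\eqref{eq:gprime}, and the second from $f\ge g^2(1-t)^2/2$. For the third,
the term $k=1$ in \eqref{eq:A} gives $A-\lambda/n\ge2t/(1-t)$. Hence
$f\,(A-\lambda/n)\ge\frac23g^2(1-t)$ by Lemma~\ref{lem:hf}.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We first collect the geometric facts, in a form that also serves in
Section~\ref{sec:hyp}. Let $\sn r=r$, with model space $\R^n$. If
$\sec\le-1$, we may instead take $\sn r=\sinh r$, with model space $\Hyp^n$.
Put $\ct=\sn'/\sn$. For a point $o\in N$, let
\[
 r=d_N(o,\cdot),\qquad \theta=r^{-1}\exp_o^{-1}\in T_oN\cong\R^m .
\]
Let $v^\perp$ be the component of $v\in TN$ orthogonal to $\partial_r$. The
Rauch and Hessian comparison theorems \cite[Chapter~6]{Pet16} state that
\begin{equation}\label{eq:Rauch}
 |d\theta(v)|\le\frac{|v^\perp|}{\sn r},\qquad
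 \Hess^Nr(v,v)\ge\ct(r)\,|v^\perp|^2 .
\end{equation}
We regard $r$ and $\theta$ as functions on $\Sigma$, and $\nabla$, $\dv$,
$\Delta$ always refer to $\Sigma$. The set $\{r=0\}\cap\overline\Omega$ is
finite. Away from it, put $\sigma=1-|\nabla r|^2\in[0,1]$. For an
orthonormal basis $(v_a)$ of $T_x\Sigma$ we have
$\sum_a|v_a^\perp|^2=n-1+\sigma$, and minimality gives
$\Delta r=\sum_a\Hess^Nr(v_a,v_a)$. Hence
\begin{equation}\label{eq:E}
 E:=\Delta r-(n-1+\sigma)\ct r\ge0 .
\end{equation}
Since $d\theta(v)\perp\theta$, any map of the form $P=g(r)\theta$ satisfies
\begin{equation}\label{eq:gradP}
\begin{aligned}
 |\nabla P_i|^2&\le g'^2\theta_i^2+\frac{g^2}{\sn^2r}(1-\theta_i^2),\\
 \sum_{i=1}^m|\nabla P_i|^2&\le(1-\sigma)g'^2+(n-1+\sigma)\frac{g^2}{\sn^2r}.
\end{aligned}
\end{equation}

The next lemma is Weinberger's centering argument \cite{Wei56}.

\begin{lemma}\label{lem:center}
Let $g\ge0$ be continuous on $[0,\infty)$, with $g(0)=0$ and $g=1$ for large
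$r$. Then $\int_\Omega g(r)\theta\,u^2=0$ for some $o\in N$.
\end{lemma}

\begin{proof}
Let $G(r)=\int_0^rg$. The function
$o\mapsto\int_\Omega G(d_N(o,\iota(x)))u(x)^2\,dx$ is $C^1$ and tends to
infinity at infinity. Its gradient is $-\int_\Omega g(r)\theta u^2$, which
vanishes at a minimum point.
\end{proof}

\begin{lemma}\label{lem:identity}
Let $f\ge0$ be a $C^1$ function and $X$ a Lipschitz vector field near
$\overline\Omega$. Suppose that $X=\frac12\nabla f+fV$, where $V$ is
measurable and $f|V|^2$ is bounded. Then
\[
 \int_\Omega\bigl(\lambda_1(\Omega)f+\dv X+f|V|^2\bigr)u^2
 =\int_\Omega f\,|\nabla u-uV|^2 .
\]
\end{lemma}

\begin{proof}
Testing the eigenvalue equation with $fu$, and integrating by parts, we get
\begin{align*}
 \lambda_1\int_\Omega fu^2
 &=\int_\Omega\bigl(f|\nabla u|^2+u\langle\nabla f,\nabla u\rangle\bigr),\\
 \int_\Omega u^2\dv X&=-\int_\Omega u\langle\nabla f+2fV,\nabla u\rangle .
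\end{align*}
Add these identities and complete the square.
\end{proof}

The equality cases will be reduced to the following statement.

\begin{lemma}\label{lem:rigid}
Let $z\in C^1[0,R]$ be positive on $[0,R)$ with $z(R)=0$. Suppose that
$\Omega\cap\{r\ge R\}$ has measure zero, and that
\[
 \sigma=0,\qquad E=0,\qquad \nabla\bigl(u/z(r)\bigr)=0
 \qquad\text{on }\Omega\cap\{0<r<R\}.
\]
Then $\Omega$ is isometric to the ball of radius $R$ in the model space.
\end{lemma}

\begin{proof}
On a component of $\Omega\cap\{r<R\}$, the function $u$ is a positive
multiple of $z(r)$. At a boundary point of this component inside $\Omega$ we
would have $r=R$ and $u=0$, which is impossible. So the component is all of
$\Omega$. As $\partial\Omega$ is Lipschitz, $u$ tends to zero there. Thus
$r:\Omega\to[0,R)$ is proper.

Since $\sigma=0$, we have $d\iota(\nabla r)=\partial_r$. The integral curves
of $\nabla r$ are therefore geodesics of $\Sigma$, and $\iota$ maps them into
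geodesic rays from $o$. By properness, the backward curve from $x$ reaches
the finite set $\Omega\cap\{r=0\}$ at time $r(x)$. Its endpoint depends
continuously on $x$, so it is always the same point $x_0$. Hence
$\Psi=\exp_o^{-1}\circ\,\iota$ takes values in $d\iota(T_{x_0}\Sigma)$, and
\[
 \exp_{x_0}\bigl(d\iota_{x_0}^{-1}\Psi(x)\bigr)=x\qquad(x\in\Omega).
\]
So $d\iota_{x_0}^{-1}\circ\Psi$ is an injective proper local diffeomorphism
into the ball of radius $R$ in $T_{x_0}\Sigma$. It is therefore onto, and it
provides normal coordinates on $\Omega$.

Write the metric in these coordinates as $dr^2+\mathsf g_r$. Since $E=0$,
the Hessian inequality in \eqref{eq:Rauch} is an equality on $T\Sigma$. Since
$\partial_r$ is tangent to $\Sigma$, the intrinsic and ambient Hessians of
$r$ agree there. Thus $\partial_r\mathsf g_r=2\ct(r)\,\mathsf g_r$, and
$\mathsf g_r$ is $\sn^2r$ times the round metric.
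\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\sn r=r$ and use the functions of Section~\ref{sec:radial}. The
hypotheses and the conclusion are invariant under scaling of the metric of
$N$, so we may assume that $\lambda_1(\Omega)=\lambda$. Then \eqref{eq:main}
reads $\sum_{i\le n}1/\gamma_i\ge n/\gamma$, and equality holds for the
Euclidean ball. It therefore suffices to assume that
\begin{equation}\label{eq:assume}
 \sum_{i=1}^n\frac1{\gamma_i}\le\frac n\gamma
\end{equation}
and to prove that $\Omega$ is isometric to the unit ball of $\R^n$.

\medskip
\noindent\textbf{Step 1. Trial space and the weighted trace.}
Choose $o$ by Lemma~\ref{lem:center}. Apply Lemma~\ref{lem:Ritz} to the
Lipschitz map $P=g(r)\theta$, and take $W$ and $S$ from
Proposition~\ref{prop:weights} with $c=5/9$. Then
\begin{equation}\label{eq:Q}
 \int_\Omega Qu^2\le0,\qquad
 Q:=\sum_{i=1}^mw_i\bigl(\gamma_iP_i^2-|\nabla P_i|^2\bigr).
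\end{equation}
In terms of $h$, the right-hand sides of \eqref{eq:gradP} are
$g^2(r^{-2}-h\theta_i^2)$ and $g^2(nr^{-2}-h+h\sigma)$. We use
\eqref{eq:weights}, which also gives $w_n\le1$, and the positivity of $h$:
\begin{align*}
 \sum_{i=1}^mw_i|\nabla P_i|^2
 &=\sum_{i=1}^n(w_i-w_n)|\nabla P_i|^2+w_n\sum_{i=1}^m|\nabla P_i|^2\\
 &\le g^2\Bigl(\frac1{r^2}\sum_{i=1}^nw_i-h\,\theta^\top W\theta+w_nh\sigma\Bigr)\\
 &\le g^2\Bigl(\frac n{r^2}-h\,\theta^\top W\theta+h\sigma\Bigr).
\end{align*}
Hence
\[
 Q\ge g^2\Bigl(\theta^\top W(\Gamma+hI)\theta-\frac n{r^2}-h\sigma\Bigr).
\]
For $r\ge1$ we have $g=1$ and $0<h\le1$. Since $\gamma\ge n+5$ and
$\tau\le2$, this gives
\begin{equation}\label{eq:outside}
 Q\ge\gamma-\tau-n-1\ge2\qquad(r\ge1).
\end{equation}
For $0<r<1$, put $s=\theta^\top S\theta\in(-1,1)$. By \eqref{eq:gain},
\begin{equation}\label{eq:inside}
 Q\ge(1-\sigma)Q_0+\sigma Q_1,
\end{equation}
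where
\[
 Q_1=g^2\Bigl(\gamma-\frac n{r^2}+(h-\tau)s+\frac59|S\theta|^2\Bigr),
 \qquad Q_0=Q_1+g^2h .
\]

\medskip
\noindent\textbf{Step 2. The comparison field.}
For $0<r<1$ define
\[
 V=\Bigl(b+\frac{sY}f\Bigr)\nabla r,\qquad
 X=\tfrac12\nabla f+fV=\xi\nabla r,\qquad \xi=-gg'+fb+sY,
\]
and set $V=X=0$ elsewhere. Since $b<0$, the first inequality in
\eqref{eq:Ycons} shows that $\xi<0$.

We check the hypotheses of Lemma~\ref{lem:identity}. At $r=1$, the function
$b$ has a simple pole and $f$ vanishes to second order. Together with
Lemma~\ref{lem:Y}, this shows that $f|V|^2$ is bounded, and that $gg'$, $fb$
and $Y$ are Lipschitz on $[0,1]$ and vanish at both endpoints. Near $r=0$,
both $\nabla s$ and $\nabla^2r$ are $O(1/r)$. So $X$ is Lipschitz, and
\begin{equation}\label{eq:T}
 \int_\Omega Tu^2=\int_\Omega f|\nabla u-uV|^2,\qquad
 T:=\lambda f+\dv X+f|V|^2 .
\end{equation}

Almost everywhere on $\{r\ge1\}$ we have $T=0$. For $0<r<1$, let $\xi_r$ be
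the derivative of $\xi$ with $s$ held fixed. Then
\[
 \dv X=\xi\Delta r+(1-\sigma)\xi_r+Y\langle\nabla s,\nabla r\rangle ,
\]
and \eqref{eq:E} gives
\begin{equation}\label{eq:Tsplit}
 T=(1-\sigma)T_0+\sigma T_1+Y\langle\nabla s,\nabla r\rangle-|\xi|E,
\end{equation}
where
\[
 T_0=\lambda f+\xi_r+\frac{n-1}r\xi+f\Bigl(b+\frac{sY}f\Bigr)^2,
 \qquad T_1=\lambda f+\frac{n\xi}r .
\]

\medskip
\noindent\textbf{Step 3. The pointwise inequality.}
Let $0<r<1$. Expanding $T_0$ in powers of $s$, and using $f'=-2gg'$,
\eqref{eq:ODE} and \eqref{eq:Y}, we obtain
\begin{align*}
 T_0&=-g'^2-g\Bigl(g''+\frac{n-1}rg'+2bg'\Bigr)
      +f\Bigl(b'+\frac{n-1}rb+b^2+\lambda\Bigr)\\
    &\qquad+s\Bigl(Y'+\frac{n-1}rY+2bY\Bigr)+\frac{s^2Y^2}f\\
    &=g^2\Bigl(\gamma-\frac n{r^2}+h+(h-\tau)s\Bigr)+\frac{s^2Y^2}f .
\end{align*}
Put $D=|S\theta|^2-s^2=|S\theta-s\theta|^2$. The second inequality in
\eqref{eq:Ycons} yields
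\begin{equation}\label{eq:zero}
 Q_0-T_0\ge g^2\Bigl(\frac59|S\theta|^2-\frac{s^2}2\Bigr)
 =g^2\Bigl(\frac D2+\frac{|S\theta|^2}{18}\Bigr).
\end{equation}
Next, $b=-rA$ and $rg'/g=1-r^2p$. Therefore
\begin{equation}\label{eq:one}
\begin{aligned}
 Q_1-T_1&=g^2\Bigl(\gamma-np+(h-\tau)s+\frac59|S\theta|^2\Bigr)
          +f\,(nA-\lambda)-\frac{nsY}r\\
        &\ge g^2(\gamma-n-1)\ge4g^2,
\end{aligned}
\end{equation}
by the third inequality in \eqref{eq:Ycons} and Lemma~\ref{lem:p}.

It remains to estimate the mixed term. The vector $v=\nabla r$ satisfies
$|v|^2=\langle v,\partial_r\rangle=1-\sigma$, so
$|v^\perp|^2=\sigma(1-\sigma)$. Also
$ds(v)=2\langle S\theta-s\theta,d\theta(v)\rangle$. By \eqref{eq:Rauch} and
\eqref{eq:Ybound},
\begin{equation}\label{eq:mixed}
 |Y\langle\nabla s,\nabla r\rangle|
 \le g^2\sqrt{D\sigma(1-\sigma)}
 \le\frac{g^2}2\bigl((1-\sigma)D+\sigma\bigr).
\end{equation}
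Combining \eqref{eq:inside} with \eqref{eq:Tsplit}--\eqref{eq:mixed}, we
arrive at
\begin{equation}\label{eq:pointwise}
 Q-T\ge g^2\Bigl(\frac{1-\sigma}{18}|S\theta|^2+3\sigma\Bigr)+|\xi|E\ge0
 \qquad(0<r<1).
\end{equation}

\medskip
\noindent\textbf{Step 4. The sharp bound and equality.}
By \eqref{eq:Q} and \eqref{eq:T},
\[
 \int_\Omega(Q-T)u^2+\int_\Omega f|\nabla u-uV|^2\le0 .
\]
Both integrands are nonnegative almost everywhere, by \eqref{eq:outside} and
\eqref{eq:pointwise}, so both vanish. By \eqref{eq:outside}, the set
$\Omega\cap\{r\ge1\}$ has measure zero. By \eqref{eq:pointwise} and
continuity, $\sigma=0$, $E=0$ and $S\theta=0$ on $\Omega\cap\{0<r<1\}$. In
particular $s=0$ there, so $\nabla u=uV=ub\nabla r$, which says that
$\nabla(u/z(r))=0$. Lemma~\ref{lem:rigid} shows that $\Omega$ is isometric
to the Euclidean unit ball. This proves \eqref{eq:main} and its equality
case.

Finally, if $\lambda_2/\lambda_1\ge\Lambda_n$, then $\gamma_i\ge\gamma$ for
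all $i$. So \eqref{eq:assume} holds, and $\Omega$ is again a Euclidean ball.
\end{proof}

\section{Comparison with hyperbolic balls}\label{sec:hyp}

In this section $\sn=\sinh$ and $\ct=\coth$, and the radial functions are
redefined accordingly. Let $R$ be the radius of $B$, and put
$\lambda=\lambda_1(B)$ and $\gamma=\lambda_2(B)-\lambda$. Let $z(r)>0$ be the
ground state of $B$, and let $b=z'/z$. The second eigenfunctions of $B$ have
the form $z_1(r)\theta_i$ with $z_1>0$ on $(0,R)$; see \cite{BL07}. Both $z$
and $z_1$ have simple zeros at $R$. So $g=z_1/z$ is smooth on $[0,R]$ and
positive on $(0,R]$, with $g(0)=0$. We normalize $g(R)=1$, extend $g$ by $1$,
and set $f=1-g^2$. On $(0,R)$,
\begin{equation}\label{eq:ODEhyp}
\begin{gathered}
 b'+(n-1)b\ct+b^2+\lambda=0,\\
 g''+\bigl((n-1)\ct+2b\bigr)g'+\Bigl(\gamma-\frac{n-1}{\sn^2}\Bigr)g=0 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:hyp}
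On $(0,R)$ we have
\[
 -nb\ct\ge\lambda,\qquad g'>0,\qquad
 \Theta:=\gamma g+n\Bigl(g'\ct-\frac g{\sn^2}\Bigr)>0 .
\]
Moreover, $g'(R)=0$ and $\gamma>n/\sn^2R$.
\end{lemma}

\begin{proof}
The identity $-z'\sn^{n-1}=\lambda\int_0^rz\sn^{n-1}$ shows that $z$ is
decreasing. Its right-hand side is therefore at least
$\lambda z(r)\sn^n(r)/(n\cosh r)$. This is the first assertion.

With $\rho=z^2\sn^{n-1}$ we have
$(\rho g')'=\rho g\,((n-1)\sn^{-2}-\gamma)$. The last factor is strictly
decreasing, and $\rho g'$ vanishes at $0$ and at $R$. Hence $\rho g'$ first
increases and then decreases, so $g'>0$. The same equation gives
$\rho g'=O((R-r)^3)$, so $g'(R)=0$.

Let $\psi=g'\ct-g\sn^{-2}$. Direct differentiation gives
$\psi'=(g''-2\psi)\ct+2g'$, and \eqref{eq:ODEhyp} gives
$g''=\psi-\Theta-2bg'$. Since $n\psi=\Theta-\gamma g$, it follows that
\[
 \Theta'+(n+1)\Theta\ct=(\gamma+2n)g'+(\gamma g-2nbg')\ct>0 .
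\]
Thus $\Theta\sn^{n+1}$ increases strictly from the value $0$ at $r=0$. So
$\Theta>0$ on $(0,R]$, and $\Theta(R)=\gamma-n/\sn^2R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
We assume that $\gamma_1\ge\gamma$ and show that $\Omega$ is isometric to
$B$. Choose $o$ by Lemma~\ref{lem:center}. Lemma~\ref{lem:Ritz} with $W=I$,
together with \eqref{eq:gradP}, gives $\int_\Omega Qu^2\le0$, where now
\[
 Q=\gamma g^2-(1-\sigma)g'^2-(n-1+\sigma)\frac{g^2}{\sn^2r}.
\]
For $r\ge R$ we have $Q\ge\gamma-n/\sn^2R>0$.

For $0<r<R$ put $V=b\nabla r$ and $X=\xi\nabla r$, where $\xi=-gg'+fb<0$,
and extend both fields by zero. Lemma~\ref{lem:identity} applies as before.
Let $T=\lambda_1(\Omega)f+\dv X+f|V|^2$. Since
$\lambda_1(\Omega)\le\lambda$, we have for $0<r<R$
\[
 T\le(1-\sigma)\bigl(\lambda f+\xi'+(n-1)\xi\ct+fb^2\bigr)
 +\sigma\bigl(\lambda f+n\xi\ct\bigr)-|\xi|E .
\]
By \eqref{eq:ODEhyp}, the coefficient of $1-\sigma$ equals
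$\gamma g^2-g'^2-(n-1)g^2\sn^{-2}$. Hence, by Lemma~\ref{lem:hyp},
\[
 Q-T\ge\sigma\bigl(g\Theta-f\,(\lambda+nb\ct)\bigr)+|\xi|E
 \ge\sigma g\Theta+|\xi|E\ge0 .
\]
Once more $\int_\Omega(Q-T)u^2+\int_\Omega f|\nabla u-uV|^2\le0$, so both
integrands vanish almost everywhere. This gives all the hypotheses of
Lemma~\ref{lem:rigid}, and $\Omega$ is isometric to $B$.
\end{proof}

\section{Open problems and further directions}\label{sec:future}

Theorem~\ref{thm:hyp} concerns only the first gap. We have not proved the
corresponding comparison of the reciprocal sum with that of a hyperbolic
ball. The argument of Section~\ref{sec:proof} needs a positive lower bound
for $h$, and we have no such bound for its hyperbolic analogue
$\sinh^{-2}r-(g'/g)^2$.

The equality statement in Theorem~\ref{thm:main} depends on the smoothness of
$\Sigma$. The cone in $\R^4$ over the Clifford torus is minimal, and the
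first nonzero eigenvalue of that torus is $2$, with multiplicity four. By
separation of variables, the unit ball of this cone has $\lambda_1=\pi^2$
and $\lambda_2=\dots=\lambda_5=j_{3/2,1}^2$. It thus gives equality in
\eqref{eq:main} with $n=3$, although it is not flat. It would be interesting
to extend Theorem~\ref{thm:main} to stationary varifolds and to determine
all equality cases in that class.

\end{document}
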